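\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=.9in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Hq}{\mathsf{H}}
\newcommand{\al}{\alpha}
\newcommand{\wh}{\widehat}
\newcommand{\OE}{}
\renewcommand{\OE}{O_{\mathbf{E}}}
\newcommand{\bP}{\boldsymbol{\Psi}}
\newcommand{\bX}{\boldsymbol{\Xi}}
\newcommand{\Term}{\mathrm{Term}}

\begin{document}

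\title[Absence of Crystalline Order in Riesz Gases]{Absence of Crystalline Order in Two-Dimensional Riesz Gases at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mermin \cite{Mer} showed that particles in the plane with a short-range interaction do not crystallize at positive temperature. The theorems of Fr\"ohlich--Pfister type that grew out of his argument leave out the long-range potentials $|x|^{-s}$, $0<s<2$, and with them the two-dimensional electron gas, $s=1$. We treat this whole range, with periodic boundary conditions, at every density and every positive temperature. For classical particles, bosons and fermions, we prove that translation symmetry is not broken. For classical particles we also prove that the Bragg amplitudes decay algebraically, uniformly over all orientations, with an exponent of the order predicted by elasticity theory. The proofs build on Rosenzweig's observation \cite{Ros}, made for point vortices with transport noise, that the second variation of a modulated energy is a commutator of Calder\'on type.
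\end{abstract}

\maketitle

\section{Introduction}
\subsection{Riesz gases}
Fix $0<s<2$ and let $\g(x)=c_s|x|^{-s}$, where $c_s>0$ is specified in \eqref{eq:heat}. Let $L\geq 8$ be such that $N\coloneqq L^2$ is an integer, and set $\T\coloneqq\R^2/L\Z^2$ and $\T^*\coloneqq\frac{2\pi}{L}\Z^2$. The energy of $N$ particles in a uniform neutralizing background is
\begin{equation}\label{eq:H}
H\coloneqq\sum_{1\le i<j\le N}\g_L(x_i-x_j),\qquad \g_L(x)\coloneqq\frac1N\sum_{q\in\T^*\setminus\{0\}}\wh\g(q)e^{iq\cdot x}.
\end{equation}
The \emph{classical Riesz gas} at inverse temperature $\beta>0$ is the probability measure on $\T^N$ with density proportional to $e^{-\beta H}$. The \emph{quantum Riesz gas} is the density matrix proportional to $e^{-\beta\Hq}$, where
\begin{equation}
\Hq\coloneqq-\hbar^2\sum_{i=1}^N\Delta_{x_i}+H
\end{equation}
is a form sum acting on bosons or fermions with a fixed finite number of spin states. By scaling, any density and coupling constant can be absorbed into $\beta$ and $\hbar$. The case $s=1$ describes electrons confined to a plane, and its crystalline phase is known as the Wigner crystal. See \cite{Lew} for a survey.

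Following Peierls and Landau, one expects long shear waves to destroy positional order in two dimensions at any positive temperature. Mermin \cite{Mer} derived this from the Bogoliubov inequality. Fr\"ohlich and Pfister \cite{FP} and Richthammer \cite{Ric} proved translation invariance of Gibbs states for large classes of short-range potentials. These arguments estimate the cost of a deformation pair by pair. For a Riesz potential, this requires $|x|^2|\nabla^2\g(x)|$ to be integrable at infinity, that is, $s>2$.

Less is known for long-range interactions. Baus \cite{Bau} and Alastuey and Jancovici \cite{AJ} used transverse displacements to adapt Mermin's inequality to classical electrons; see \cite{MM} for the logarithmic potential. Arguments of this kind bound the density amplitude at one prescribed wave vector, and their rate is logarithmic. For the logarithmic potential, Lebl\'e \cite{Leb} proved that the local limits of the classical gas are translation invariant. For $0<s<2$, we know of no proof that the pure phases are translation invariant, and of no rigorous result for quantum particles.

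There is also a quantitative question. Elasticity theory predicts that positional order at wave vector $K$ decays algebraically in a two-dimensional solid, with an exponent proportional to $|K|^2/\beta$ \cite{NH}. For spin systems, an upper bound of this form is the theorem of McBryan and Spencer \cite{MS}; see also \cite{ISV}. We are not aware of such a bound for any Riesz gas.

\subsection{Main results}
We write $\langle\cdot\rangle$ for the expectation in either Gibbs state, and $\E$ for the expectation under the law of the particle positions. A classical observable is \emph{supported in} $A\subset\T$ if it is a bounded measurable function of the configuration in $A$. A quantum observable is supported in $A$ if it is a bounded, number-conserving operator on Fock space which acts only on the factor associated with $A$. The translate of an observable $F$ by $\zeta\in\R^2$ is denoted by $\tau_\zeta F$.

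\begin{thm}[Translations are not broken]\label{thm:1}
Consider the classical or the quantum Riesz gas, with $0<s<2$ and $\beta>0$. There is a constant $C$, independent of $L$, with the following property. Let $0<4r\le R\le L/4$ and $|\zeta|\le r$. If $F$ is supported in $B_r$, $F'$ is supported in $\T\setminus B_R$, and $\|F\|,\|F'\|\le1$, then
\begin{equation}
\big|\langle(\tau_\zeta F)F'\rangle-\langle FF'\rangle\big|\le \frac{C|\zeta|}{\sqrt{\ln(R/r)}}.
\end{equation}
\end{thm}

The Gibbs state on the torus is translation invariant in any case, so the content of Theorem \ref{thm:1} lies in the factor $F'$. Even complete knowledge of the system outside $B_R$ does not pin the system in $B_r$.

For the second result, let $\mu\coloneqq\sum_{i}\sum_{\lambda\in L\Z^2}\delta_{x_i+\lambda}$ be the periodic configuration. Given $\omega\in C_c^\infty(B_1)$, define the Bragg amplitude in a window of size $\ell$ by
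\begin{equation}\label{eq:amp}
a_\ell(K)\coloneqq\ell^{-2}\int_{\R^2}\omega(y/\ell)e^{-iK\cdot y}\,d\mu(y),\qquad K\in\R^2.
\end{equation}
In a crystal with $K$ in its reciprocal lattice, $a_\ell(K)$ stays of order one as $\ell\to\infty$.

\begin{thm}[Algebraic decay]\label{thm:2}
Consider the classical Riesz gas, with $0<s<2$ and $\beta>0$, and let $\kappa>0$. There are constants $c_0=c_0(s)>0$ and $C=C(s,\beta,\kappa,\omega)$ such that, for $1\le\ell\le L/8$,
\begin{equation}\label{eq:main}
\E\Big(\sup_{\kappa\le|K|\le2\kappa}|a_\ell(K)|\Big)\le C\ell^{-\eta},\qquad \eta\coloneqq c_0\min\Big\{1,\frac{\kappa^2}{1+\beta}\Big\}.
\end{equation}
\end{thm}

\begin{cor}\label{cor}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For the classical gas, the maximum of $|N^{-1}\sum_je^{-iK\cdot x_j}|$ over $K\in\T^*$ with $\kappa\le|K|\le2\kappa$ has expectation at most $CN^{-\eta/2}$.
\item Let $P$ be a weak limit point of the law of $\mu$ as $L\to\infty$, for the classical or the quantum gas. Then the conditional law of $P$ given the tail $\sigma$-field is almost surely translation invariant. In the classical case, \eqref{eq:main} holds under $P$ for all $\ell\ge1$.
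\end{enumerate}
\end{cor}

\begin{remark}
It matters that the supremum in \eqref{eq:main} is inside the expectation. A perfect crystal with a uniformly random orientation has $\E|a_\ell(K)|\lesssim\ell^{-1}$ for each fixed $K\ne0$. A bound at a fixed wave vector therefore does not exclude it.
\end{remark}

\begin{remark}
At low temperature, $\eta$ has the dependence on $\kappa$ and $\beta$ predicted in \cite{NH}. We prove no matching lower bound and make no claim about orientational order. We do not treat confining potentials, and in the quantum case we obtain only the logarithmic rate.
\end{remark}

\subsection{Road map of proofs}
Let $\nu\coloneqq\mu-dx$. The energy $H$ is the modulated energy of the configuration relative to the uniform background, in the sense of \cite{Ser}. Let $v$ be a divergence-free vector field, and put $D_v\coloneqq\sum_iv(x_i)\cdot\nabla_{x_i}$ and $\tilde v\coloneqq(v\cdot\nabla)v$. The cost of moving the particles along $v$ is governed by
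\begin{equation}\label{eq:second}
D_v^2H=\frac12\iint_{x\ne y}\Big(\nabla^2\g_L(x-y):(v(x)-v(y))^{\otimes2}+\nabla\g_L(x-y)\cdot(\tilde v(x)-\tilde v(y))\Big)d\nu(x)d\nu(y).
\end{equation}

For the logarithmic potential, the same expression arises in \cite{Ros} as the It\^o correction produced by transport noise. The key idea there is not to take absolute values. Instead, \eqref{eq:second} is read as a Calder\'on commutator in the sense of Christ and Journ\'e \cite{CJ}, acting on the smeared charges. It is then bounded by $\|\nabla v\|_\infty^2$ times the modulated energy, plus a term that counts close pairs. Related estimates appear in \cite{LS}, and extensions to Riesz potentials in \cite{NRS,RS,HRS}. This cancellation is what Mermin's argument lacks when $s<2$. We need two versions of it. Our vector fields are smooth at a known scale, so we can prove both directly, without the $L^2$ theorem of \cite{CJ}.

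The first version, Proposition \ref{prop:mean}, holds on average and concerns plane shear waves. The Fourier computation behind it goes back in substance to \cite{Bau,AJ}. Combined with the relative entropy method of \cite{FP}, it gives Theorem \ref{thm:1}.

An averaged bound cannot by itself give a power law, since order might survive in rare regions that are unusually stiff. The second version, Proposition \ref{prop:cond}, excludes this. It says that a deformation of unit size on a disc of radius $R$ has bounded cost \emph{even after the Gibbs measure is reweighted} by any function that is insensitive to moving one particle. To prove it, we bound \eqref{eq:second} by a localized modulated energy and control that energy by resampling a single particle. The resampling is in the spirit of Widom's insertion formula \cite{Wid} and of Thoma's maximum principle \cite{Tho}. For local laws without reweighting, see \cite{PS}.

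To prove Theorem \ref{thm:2}, we take the local order parameter itself as the weight and rotate a disc of radius $R$ by an angle of order $1/R$. Integration by parts shows that the order $M(R)$ surviving at scale $R$ satisfies $M(R)\lesssim-RM'(R)+R^{-\al}$ for some $\al>0$, which forces a power law. The supremum over $K$ is handled by sampling $K$ from the periodogram of the whole window.

\subsection{Organization of article}
Section \ref{sec:pre} fixes notation and records two general facts about Gibbs states. Section \ref{sec:ME} contains the estimates for the energy and the potential. Section \ref{sec:key} proves the two commutator estimates, and Section \ref{sec:MR} deduces the main results. Appendix \ref{sec:app} contains two bounds for bilinear forms.

\section{Preliminaries}\label{sec:pre}
\subsection{Basic Notation}
Put $\al\coloneqq1-s/2\in(0,1)$. We identify functions and measures on $\T$ with periodic ones on $\R^2$. Integrals are over $\R^2$ unless marked otherwise, and $\nu(\phi)\coloneqq\int\phi\,d\nu$. We write $\wh f(k)=\int fe^{-ik\cdot x}dx$, $B_r=B(0,r)$, $y^\perp=(-y_2,y_1)$ and $f_\pm=\max\{\pm f,0\}$. With $\rho_q\coloneqq N^{-1}\sum_je^{-iq\cdot x_j}$, we have $\nu=\sum_{q\in\T^*\setminus\{0\}}\rho_qe^{iq\cdot x}$.

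We fix three smooth profiles:
\begin{itemize}[leftmargin=*]
\item a radial probability density $\chi$ supported in $B_{1/2}$;
\item a divergence-free field $V$ supported in $B_1$, with $V(y)=y^\perp$ on $B_{1/2}$;
\item a function $0\le W\le1$ supported in $B_3$, with $W=1$ on $B_2$.
\end{itemize}
The constants $C_0,C_1,c_0$ depend only on $s$ and these profiles. The constant $C$ may also depend on $\beta$, $\hbar$, the number of spin states, $\kappa$ and $\omega$. No constant depends on $L$, $\ell$, $R$ or $r$ unless we say so. The symbol $\OE(\epsilon)$ denotes a random variable $\mathcal R$ with $\E|\mathcal R|\le C\epsilon$.

\subsection{Harmonic Analysis}
Let $p_t(x)\coloneqq(4\pi t)^{-1}e^{-|x|^2/4t}$. As in \cite{FL,HRS}, we split the potential into positive definite pieces:
\begin{equation}\label{eq:heat}
\g_{a,b}\coloneqq\int_a^bt^{\al-1}p_t\,dt,\qquad \g\coloneqq\g_{0,\infty}=c_s|x|^{-s},\qquad\wh\g(k)=\Gamma(\al)|k|^{-2\al}.
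\end{equation}
For every $T>0$,
\begin{equation}\label{eq:ghat}
c_0|k|^{-2\al}e^{-2T|k|^2}\le\wh\g_{T,\infty}(k)\le C_0|k|^{-2\al}e^{-T|k|^2}.
\end{equation}
Let $J_r$ be the function with $\wh J_r(k)=(1+r^2|k|^2)^{-2}$. It is positive, bounded, radially decreasing and exponentially decaying.

\begin{lemma}\label{lem:HA}
There is a positive, continuous, radially decreasing probability density $\Pi$ with $\wh\Pi\,\wh\g=\wh\g_{1,\infty}$. Moreover, $\int_\T f_+^2\,(-\Delta)^\al f\ge0$ for every smooth real function $f$ on $\T$.
\end{lemma}
\begin{proof}
Take $\Pi=\frac{\sin\pi\al}{\pi}\int_1^\infty t^{-1}(t-1)^{-\al}p_t\,dt$. As functions of $x=|k|^2$, both $\wh\Pi$ and $\wh\g_{1,\infty}/\wh\g$ vanish at infinity and have derivative $-x^{\al-1}e^{-x}/\Gamma(\al)$. So they coincide, and $\wh\Pi(0)=1$.

The second claim is a case of the Stroock--Varopoulos inequality. The operator $(-\Delta)^\al$ is a positive superposition of the operators $f\mapsto f-p_t*f$, and
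\[
\int_\T f_+^2(f-p_t*f)=\frac12\int_\T\int p_t(x-y)\big(f_+(x)^2-f_+(y)^2\big)\big(f(x)-f(y)\big)dy\,dx\ge0.\qedhere
\]
\end{proof}

\subsection{Gibbs states}
Let $\varrho$ denote the Gibbs state. Let $v$ be smooth and divergence-free on $\T$, and let its flow $\Phi_t$ act on all the particles. Classically, let $\varrho_t$ be the pushforward of $\varrho$ by $\Phi_t$. In the quantum case, let $\varrho_t\coloneqq U_t\varrho U_t^*$, where $U_t\psi\coloneqq\psi\circ\Phi_{-t}$ is unitary.

Let $E_v(t)$ be the mean energy in $\varrho_t$. It equals $\E(H\circ\Phi_t)$, plus, in the quantum case with $\varrho=\sum_m\pi_m|\psi_m\rangle\langle\psi_m|$, the kinetic term
\begin{equation}\label{eq:kin}
\hbar^2\sum_m\pi_m\sum_{i=1}^N\int_{\T^N}\big|(\nabla\Phi_t(x_i))^{-T}\nabla_{x_i}\psi_m\big|^2.
\end{equation}
For fixed $L$ and $|t|\le1$, each time derivative of $\g_L(\Phi_tx-\Phi_ty)$ is bounded by a multiple of $1+|\g_L(x-y)|$. Hence $E_v$ is smooth, and $\Omega(v)\coloneqq E_v''(0)$ is a quadratic form in $v$. This form is continuous in the $C^2$ norm and invariant under translations of $v$.

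\begin{lemma}\label{lem:ent}
In total variation norm, respectively trace norm, $\|\varrho_1-\varrho\|_1\le\sqrt{\beta\Omega(v)}$.
\end{lemma}
\begin{proof}
The states $\varrho_t$ and $\varrho$ have the same entropy. So the relative entropy of $\varrho_t$ with respect to $\varrho$ is $\beta(E_v(t)-E_v(0))$. This is nonnegative, whence $E_v'(0)=0$. Pinsker's inequality, classical or quantum \cite{OP}, bounds the squared norm of the difference of two states by twice their relative entropy. Thus $\|\varrho_t-\varrho\|_1^2\le\beta\Omega(v)t^2+o(t^2)$. By the group property, $\|\varrho_1-\varrho\|_1\le n\|\varrho_{1/n}-\varrho\|_1$. Let $n\to\infty$.
\end{proof}

In the classical case, $e^{-\beta H}$ is smooth and vanishes to infinite order at collisions. Therefore
\begin{equation}\label{eq:ibp}
\E(D_vf)=\beta\,\E(f\,D_vH)
\end{equation}
for every $f$ that is smooth away from collisions and grows at most polynomially near them, together with its gradient.

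\begin{lemma}\label{lem:fisher}
In the classical case, let $\bP$ be a smooth function on $\T^N$ with values in a Hilbert space, and let $G=\|\bP\|^2$. Then
\[
\beta^2\,\E\big(G(D_vH)^2\big)\le2\beta\,\E(G\,D_v^2H)+4\,\E\|D_v\bP\|^2.
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:ibp} to $f=G\,D_vH$, and use $|D_vG\,D_vH|\le\frac\beta2G(D_vH)^2+\frac2\beta\|D_v\bP\|^2$.
\end{proof}

\section{The Modulated Energy}\label{sec:ME}
\subsection{Setup}
Define the potentials
\[
h\coloneqq\sum_j\g_L(\cdot-x_j),\qquad h_i\coloneqq\sum_{j\ne i}\g_L(\cdot-x_j),\qquad u_t\coloneqq p_t*\nu,\qquad h^T\coloneqq\int_T^\infty t^{\al-1}u_t\,dt.
\]
All have mean zero on $\T$, and $2H=\sum_ih_i(x_i)$. Put also $\mathcal S_T(x)\coloneqq\int_{y\ne x}\g_{0,T}(x-y)d\mu(y)\ge0$.

Splitting $\g_L$ at time $T\in[\frac1{16},2]$ gives
\begin{equation}\label{eq:split}
h=\g_{0,T}*\mu-\frac{T^\al}{\al}+h^T,\qquad\big|h_i(x_i)-\mathcal S_T(x_i)-h^T(x_i)\big|\le C_0.
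\end{equation}
The error in the second formula consists of a constant, the images $\sum_{\lambda\ne0}\g_{0,T}(\lambda)$ of $x_i$, and the smeared self-energy $N^{-1}\sum_{q\ne0}\wh\g_{T,\infty}(q)$. All three are bounded. Summing over $i$,
\begin{equation}\label{eq:coer}
\sum_i\mathcal S_T(x_i)+N\sum_{q\ne0}\wh\g_{T,\infty}(q)|\rho_q|^2\le2H+C_1N.
\end{equation}
In particular $2H\ge-C_1N$.

\begin{lemma}\label{lem:en}
In both cases $\E H\le CN$, and in the quantum case the mean kinetic energy is at most $CN$. Moreover $\E\,\mu(B(x,1))^2\le C$ for all $x$. For each bounded, integrable, radially decreasing $f\ge0$,
\begin{equation}\label{eq:crude}
\E(f*\mu(x))^2\le C_f,\qquad \E\sum_if*\mu(x_i)\le C_fN.
\end{equation}
\end{lemma}
\begin{proof}
Classically, $\E H$ decreases in $\beta$ and vanishes at $\beta=0$.

In the quantum case, let $\mathcal Z(\beta)$ be the partition function. By convexity, $\frac\beta2\langle\Hq\rangle\le\ln\mathcal Z(\beta/2)-\ln\mathcal Z(\beta)$. If there are $n$ spin states, then $2H\ge-C_1N$ and comparison with the free grand canonical gas at fugacity $\frac12$ give
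\[
\mathcal Z(\beta/2)\le e^{CN}2^N\prod_{q\in\T^*}\big(1-\tfrac12e^{-\beta\hbar^2|q|^2/2}\big)^{-n}\le e^{CN}.
\]
To see that $\mathcal Z(\beta)\ge e^{-CN}$, use a trial state. For bosons take the constant function. For fermions take a Slater determinant of the $N$ lowest plane waves, whose direct term vanishes and whose exchange term is negative. Thus $\langle\Hq\rangle\le CN$, and both energy bounds follow.

Since $\g_{0,1}\ge c_0$ on $B_2$, inequality \eqref{eq:coer} and translation invariance give $\E\,\mu(B(x,1))^2\le C$. Finally, \eqref{eq:crude} follows by covering the plane with unit discs and applying Cauchy--Schwarz.
\end{proof}

\subsection{Bounds on the Potential}
The rest of this section concerns the classical gas. We call a continuous function $G:\T^N\to[0,1]$ \emph{$\delta$-insensitive} if moving one particle changes it by at most $\delta\le1$.

\begin{lemma}[Resampling]\label{lem:res}
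Let $G$ be $\delta$-insensitive and let $w\ge0$ be bounded on $\T$. Then
\begin{align}
\E\Big(G\sum_iw(x_i)e^{\beta h_i(x_i)}\Big)&\le(\E G+\delta)\int_\T w,\label{eq:up}\\
\E\Big(G\int_\T w\,e^{-\beta(C_1+(1-1/N)h)}\Big)&\le\E\Big((G+\delta)\sum_iw(x_i)\Big).\label{eq:down}
\end{align}
\end{lemma}
\begin{proof}
Let $G_i$ be the supremum of $G$ over $x_i$, so that $G\le G_i\le G+\delta$. Given the other particles, $x_i$ has density $e^{-\beta h_i}/z_i$. By Jensen's inequality, $z_i=\int_\T e^{-\beta h_i}\ge N$. Hence
\[
\E\big(G_iw(x_i)e^{\beta h_i(x_i)}\big)=\E(G_i/z_i)\int_\T w\le\frac{\E G+\delta}{N}\int_\T w.
\]
Summing over $i$ gives \eqref{eq:up}. The same conditioning gives
\[
\E\Big(G_i\int_\T w(y)e^{\beta(h_i(x_i)-h_i(y))}dy\Big)=N\,\E\big(G_iw(x_i)\big).
\]
Average this identity over $i$, bound $G_i$ from below by $G$ on the left, and apply Jensen's inequality to the average. Since
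\[
\frac1N\sum_i\big(h_i(x_i)-h_i(y)\big)=\frac{2H}N-\Big(1-\frac1N\Big)h(y)\ge-C_1-\Big(1-\frac1N\Big)h(y),
\]
we obtain \eqref{eq:down}.
\end{proof}

\begin{lemma}\label{lem:pot}
We have $\sum_{q\ne0}|q|^{-4\al}(1+|q|^2)^{-2}\,\E|\rho_q|^2\le C$. Consequently, for $r\ge\frac12$, $t\ge\frac14$, $R\ge1$, $|\gamma|\le4$ and every $x$,
\begin{equation}\label{eq:L2}
\begin{gathered}
\E|J_r*\nu(x)|^2\le Cr^{-4\al},\qquad\E|u_t(x)|^2\le Ct^{-2\al},\\
\E|\nu(R^{-2}\chi((\cdot-x)/R))|^2\le CR^{-4\al},\qquad\E|(R\partial)^\gamma h^{R^2}(x)|^2\le C.
\end{gathered}
\end{equation}
\end{lemma}
\begin{proof}
The terms with $|q|\ge1$ are controlled by the second bound in \eqref{eq:crude} with $f=J_1$. Since $\wh\chi\ge\frac12$ on $B_1$, for the other terms it suffices to show that $\tilde h\coloneqq\chi*h$ satisfies $\E\int_\T\tilde h^2\le CN$.

Lemma \ref{lem:res} with $G=w=1$ and $\delta=0$ gives
\[
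\E\,h_-(x)^4\le C,\qquad\E\sum_ih_i(x_i)_+^2\le CN.
\]
The first bound takes care of $\tilde h_-\le\chi*h_-$. For the positive part, note that $(-\Delta)^\al\tilde h=\Gamma(\al)(\chi*\mu-1)$. By Lemma \ref{lem:HA},
\[
\int_\T\tilde h_+^2\le\int_\T\tilde h_+^2\,(\chi*\mu)\le\sum_i\sup_{B(x_i,1)}\tilde h_+^2.
\]
The density $\Pi$ is bounded below on $B_2$, and $\Pi*h=h^1$. So on $B(x_i,1)$, by \eqref{eq:split},
\[
\tilde h_+\le C_0\,\Pi*h_+(x_i)=C_0\big(h^1(x_i)+\Pi*h_-(x_i)\big)\le C_0\big(h_i(x_i)_++C_0+\Pi*h_-(x_i)\big).
\]
Finally, $\E\sum_i(\Pi*h_-(x_i))^2\le\E\int_\T h_-^2\,(\Pi*\mu)\le CN$ by Cauchy--Schwarz and \eqref{eq:crude}. This proves the first assertion.

By translation invariance, the $\rho_q$ are orthogonal. So for any Fourier multiplier $\sigma$,
\[
\E|\sigma(D)\nu(x)|^2\le C\sup_q|\sigma(q)|^2|q|^{4\al}(1+|q|^2)^2.
\]
Together with \eqref{eq:ghat}, this gives \eqref{eq:L2}.
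\end{proof}

\subsection{Coerciveness of the Local Energy}
Let $2\le R\le L/6$ and $w\coloneqq W(\cdot/R)$, so that $w$ is supported in one period cell. Define the localized modulated energy and its positive counterpart by
\[
\mathcal E_R\coloneqq\sum_iw(x_i)h_i(x_i)-\int wh,\qquad
\mathcal Q_R\coloneqq\int w\,\mathcal S_2\,d\mu+\int_1^{R^2}t^{\al-1}\int w\,u_{t/4}^2\,dx\,dt.
\]

\begin{prop}\label{prop:loc}
We have $\mathcal Q_R\le3\mathcal E_R+C_0R^2+\OE(R^{2-\al})$. If $G$ is $\delta$-insensitive, then
\begin{equation}\label{eq:loc}
R^{-2}\,\E(G\mathcal Q_R)\le C_0(1+\beta^{-1})\,\E G+C(\delta+R^{-\al}).
\end{equation}
\end{prop}
\begin{proof}
Let $T\in\{\frac12,2\}$. By \eqref{eq:split},
\[
\mathcal E_R\ge\int w\,\mathcal S_T\,d\mu+\int wh^T\,d\nu-\mu(w*\g_{0,T})-C_0\mu(w).
\]
By \eqref{eq:lin} with $r=R$ and by \eqref{eq:L2}, each of $\nu(w)$, $\nu(w*\g_{0,T})$ and $\nu(wh^{R^2})$ is $\OE(R^{2-2\al})$. For $T\le t\le R^2$, apply Lemma \ref{lem:freeze} with $c(x,y)=w(x)$ and $p_t=p_{t/2}*p_{t/2}$. It gives
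\[
\int wu_t\,d\nu=\int wu_{t/2}^2\,dx+\OE(Rt^{1/2-2\al}).
\]
Since $\sqrt t/R\le(\sqrt t/R)^\al$ in this range,
\begin{equation}\label{eq:tint}
\int_{1/2}^{R^2}t^{\al-1}\,R^{-1}t^{1/2-2\al}\,dt\le C_0R^{-\al}.
\end{equation}
Therefore
\[
\int w\,\mathcal S_T\,d\mu+\int_T^{R^2}t^{\al-1}\int wu_{t/2}^2\,dx\,dt\le\mathcal E_R+C_0R^2+\OE(R^{2-\al}).
\]
Both terms on the left are nonnegative. Use $T=2$ for the first term of $\mathcal Q_R$. For the second, use $T=\frac12$ and substitute $t\mapsto2t$, which costs a factor $2^\al\le2$. This proves the first claim.

Next, the inequality $y\le\beta^{-1}e^{\beta y}$ gives
\[
h_i(x_i)\le\beta^{-1}e^{\beta h_i(x_i)},\qquad-h\le2C_1+2\beta^{-1}e^{-\beta(C_1+(1-1/N)h)}.
\]
Insert these bounds in $\mathcal E_R$ and apply Lemma \ref{lem:res}. As $\mu(w)=\int w+\OE(R^{2-2\al})$ and $G\le1$, we obtain \eqref{eq:loc}.
\end{proof}

\section{Key Propositions}\label{sec:key}
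We now state and prove the two estimates for the commutator \eqref{eq:second}.

\begin{prop}\label{prop:mean}
Let $k\in\T^*\setminus\{0\}$, $e\coloneqq k^\perp/|k|$ and $v(x)\coloneqq e\cos(k\cdot x)$. For the classical and the quantum gas,
\[
|\E(D_v^2H)|\le CN|k|^2.
\]
\end{prop}

\begin{prop}\label{prop:cond}
Consider the classical gas. Let $2\le R\le L/6$ and $x_0\in\R^2$, and let $v$ be the periodization of $V((\cdot-x_0)/R)$. If $G$ is $\delta$-insensitive, then
\[
\E\big(G\,|D_v^2H|\big)\le C_0(1+\beta^{-1})\,\E G+C(\delta+R^{-\al}).
\]
\end{prop}

\subsection{Proof of Proposition \ref{prop:mean}}
Here $\tilde v=0$. The law of the positions is translation invariant, and the average of $(\cos(a+\theta)-\cos(b+\theta))^2$ over $\theta$ is $1-\cos(a-b)$. Hence
\[
\E(D_v^2H)=\E\sum_{i<j}\big(1-\cos k\cdot(x_i-x_j)\big)\,\partial_e^2\g_L(x_i-x_j)=\Term_1+\Term_2,
\]
where the two terms are the contributions of $\g_{0,1}$ and $\g_{1,\infty}$.

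\begin{description}[leftmargin=*]
\item[Estimate for $\Term_1$] We have $|x|^2|\nabla^2\g_{0,1}(x)|\le C_0\g_{0,2}(x)$, and the cosine is periodic. So $|\Term_1|\le C_0|k|^2\,\E\sum_i\mathcal S_2(x_i)\le CN|k|^2$, by \eqref{eq:coer} and Lemma \ref{lem:en}.

\item[Estimate for $\Term_2$] If $|k|\ge1$, use $|\nabla^2\g_{1,\infty}(x)|\le C_0(1+|x|)^{-2-s}$ and \eqref{eq:crude} to get $|\Term_2|\le CN$. Now let $|k|\le1$. The kernel is smooth and vanishes at the origin, so we may add the terms with $i=j$. Since $e\cdot k=0$,
\[
\Term_2=\frac N2\sum_{q}\sigma(q)\,\E|\rho_q|^2,\qquad\sigma(q)\coloneqq(e\cdot q)^2\Big(\frac{\wh\g_{1,\infty}(q+k)+\wh\g_{1,\infty}(q-k)}2-\wh\g_{1,\infty}(q)\Big),
\]
with $\sigma(q)=0$ when $e\cdot q=0$. We claim that
\[
|\sigma(q)|\le C_0|k|^2|q|^{-2\al}e^{-|q|^2/8}.
\]
For $|q|\ge2|k|$, this follows from Taylor's formula and $|\nabla^2\wh\g_{1,\infty}(q')|\le C_0|q'|^{-2\al-2}e^{-|q'|^2/2}$. For $|q|\le2|k|$, each $q'\in\{q,q\pm k\}$ satisfies $|e\cdot q|\le|q'|\le3|k|$. So $|\sigma(q)|\le C_0|k|^{2-2\al}$, which gives the claim again.

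By \eqref{eq:ghat}, $|\sigma|\le C_0|k|^2\wh\g_{1/16,\infty}$. Then \eqref{eq:coer} and Lemma \ref{lem:en} give $|\Term_2|\le CN|k|^2$. \qed
\end{description}

\subsection{Proof of Proposition \ref{prop:cond}}
We may assume $x_0=0$. Let $v_0\coloneqq V(\cdot/R)$ on $\R^2$, and let $\tilde v_0\coloneqq(v_0\cdot\nabla)v_0$. Define $\D\coloneqq v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$, and define $\D_0$ in the same way from $v_0$. Put
\begin{align*}
\K_t(x,y)&\coloneqq\D_0\D\,[p_t(x-y)]\\
&=\nabla^2p_t(x-y):(v_0(x)-v_0(y))\otimes(v(x)-v(y))+\nabla p_t(x-y)\cdot(\tilde v_0(x)-\tilde v_0(y)).
\end{align*}
The sum of $\K_t(x+\lambda,y+\lambda)$ over $\lambda\in L\Z^2$ is $\D^2[p_t(x-y)]$, which vanishes when $x-y\in L\Z^2$. Unfolding the torus therefore gives
\[
2D_v^2H=\int_0^\infty t^{\al-1}\iint\K_t\,d\mu\,d\mu\,dt=\Term_1+\Term_2+\Term_3,
\]
where the terms correspond to $t\le1$, $1\le t\le R^2$ and $t\ge R^2$. Because $v$ and $v_0$ are divergence-free, $\int\K_t\,dx=\int\K_t\,dy=0$. So for any $t$ we may replace $\mu\otimes\mu$ by $\nu\otimes\nu$.

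\begin{description}[leftmargin=*]
\item[Estimate for $\Term_1$] The kernel $\K_t$ vanishes on the diagonal and satisfies
\[
|\K_t(x,y)|\le C_0R^{-2}p_{2t}(x-y)\big(1_{B_R}(x)+1_{B_R}(y)\big).
\]
Hence $|\Term_1|\le C_0R^{-2}\int w\,\mathcal S_2\,d\mu$.

\item[Estimate for $\Term_2$] We put $\K_t$ in the commutator form of \cite{CJ,Ros}. Write $v(x)-v(y)=(m_{x,y}\nabla v)(x-y)$, where $m_{x,y}f$ is the mean of $f$ on the segment $[x,y]$, and do the same for $v_0$ and $\tilde v_0$. Then
\[
\K_t(x,y)=R^{-2}\sum_{|\gamma|\in\{2,4\}}c_\gamma(x,y)\Big(\frac{x-y}{\sqrt t}\Big)^\gamma p_t(x-y).
\]
The coefficients $c_\gamma$ are linear combinations of $R^2(m_{x,y}\partial v_0)(m_{x,y}\partial v)$ and $R^2m_{x,y}\partial\tilde v_0$. They vanish unless $[x,y]$ meets $B_R$, and $|\nabla^jc_\gamma|\le C_0R^{-j}$ for $j\le9$.

The Fourier transform of $(z/\sqrt t)^\gamma p_t(z)$ is a polynomial in $\sqrt t\,k$ times $e^{-t|k|^2}$. So this function equals $p_{t/4}*\Theta_{\gamma,t}*p_{t/4}$, where $\Theta_{\gamma,t}=t^{-1}\Theta_\gamma(\cdot/\sqrt t)$ and $\Theta_\gamma$ is a fixed Schwartz function. By Lemma \ref{lem:freeze},
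\[
\Big|\iint\K_t\,d\nu\,d\nu\Big|\le C_0R^{-2}\sum_\gamma\int_{B_R}|u_{t/4}|\,|\Theta_{\gamma,t}*u_{t/4}|\,dx+\OE(R^{-1}t^{1/2-2\al}).
\]
By Cauchy--Schwarz, each integral on the right is at most $C_0\int(1_{B_R}+|\Theta_{\gamma,t}(-\,\cdot)|*1_{B_R})\,u_{t/4}^2\,dx$. The weight here is at most $C_0w$ on $B_{2R}$, and its integral outside $B_{2R}$ is at most $C_0R\sqrt t$. Using \eqref{eq:L2} for the outer part, and then \eqref{eq:tint},
\[
|\Term_2|\le C_0R^{-2}\int_1^{R^2}t^{\al-1}\int w\,u_{t/4}^2\,dx\,dt+\OE(R^{-\al}).
\]

\item[Estimate for $\Term_3$] Let $r=\sqrt t\ge R$. Up to signs and the exchange of $x$ and $y$, the kernel $\K_t$ is a sum of
\[
\nabla^2p_t(x-y):v_0(x)^{\otimes2},\qquad\nabla p_t(x-y)\cdot\tilde v_0(x),\qquad\nabla^2p_t(x-y):v_0(x)\otimes v(y).
\]
In the notation of Lemma \ref{lem:bil}, the first two kernels have $\|\cdot\|_{R,r}\le C_0R/r$, and the third has $\|\cdot\|_{R,R}\le C_0(R/r)^2$. That lemma gives
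\[
\E|\Term_3|\le C\int_R^\infty r^{2\al}\Big((Rr)^{-2\al}\frac Rr+R^{-4\al}\frac{R^2}{r^2}\Big)\frac{dr}r\le CR^{-2\al},
\]
because $\al<1$.
\end{description}

Adding the three estimates, $|D_v^2H|\le C_0R^{-2}\mathcal Q_R+\OE(R^{-\al})$. Multiply by $G\le1$ and apply \eqref{eq:loc}. \qed

\section{Proof of Main Results}\label{sec:MR}
\subsection{Proof of Theorem \ref{thm:1}}
First let $v=e\cos(k\cdot x)$ be as in Proposition \ref{prop:mean}. Then $\Phi_t(x)=x+tv(x)$ and $(\nabla\Phi_t)^{-1}=I-t\nabla v$. So the second derivative of \eqref{eq:kin} is at most $2|k|^2$ times the kinetic energy. By Lemma \ref{lem:en} and Proposition \ref{prop:mean}, $\Omega(v)\le CN|k|^2$.

A smooth divergence-free field of mean zero is a sum of multiples of translates of such waves, with one term for each pair $\pm k$. Since $\Omega$ is translation invariant, different pairs are orthogonal for $\Omega$. By Parseval's identity,
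\begin{equation}\label{eq:Omega}
\Omega(v)\le C\int_\T|\nabla v|^2.
\end{equation}

Fix a smooth function $\vartheta$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Let $\psi$ be the linear function with $\nabla^\perp\psi=\zeta$, and take
\[
v\coloneqq\nabla^\perp\Big(\psi(x)\,\vartheta\Big(\frac{\ln(|x|/2r)}{\ln(R/2r)}\Big)\Big).
\]
Then $v=\zeta$ on $B_{2r}$ and $v=0$ outside $B_R$. In between, $|\nabla v|\le C_0|\zeta|/(|x|\ln(R/2r))$. Thus \eqref{eq:Omega} gives $\Omega(v)\le C|\zeta|^2/\ln(R/r)$.

The map $\Phi_1$ sends $B_r-\zeta$ onto $B_r$ by a translation, and it is the identity outside $B_R$. With the convention that $\tau_\zeta F$ is supported in $B_r-\zeta$, the expectation of $FF'$ in $\varrho_1$ is therefore $\langle(\tau_\zeta F)F'\rangle$. Lemma \ref{lem:ent} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:2}}
We may assume $|\omega|\le1$. We may also assume $\ell\ge\max\{4,1/\kappa\}$, since $\E\,\mu(B_\ell)=\pi\ell^2$. Write $a=a_\ell$ and $\mu^\omega\coloneqq\omega(\cdot/\ell)\mu$. Let $\A\coloneqq\{\kappa/2\le|K|\le3\kappa\}$, and let $\|\cdot\|$ be the norm of $L^2(\A,\ell^2dK)$. Throughout, $2\le R\le\sqrt\ell$ and $|x|\le2\ell$, and $v$ is the periodization of $V((\cdot-x)/R)$.

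\medskip\noindent\emph{Step 1: sampling the wave vector.} Put
\[
b\coloneqq\frac{a}{\sqrt{1+\|a\|^2}}.
\]
Then $\|b\|\le1$, and $b$ is a $1$-Lipschitz function of $a$. For any finite measure $\sigma$, convolution with a small bump and Plancherel's theorem give $\int_\A|\wh\sigma|^2dK\le C\int|\sigma|(B(y,1))^2dy$. Together with Lemma \ref{lem:en}, this yields
\begin{equation}\label{eq:b}
\E\|a\|^2\le C,\qquad\E\|D_vb\|^2\le\E\|D_va\|^2\le CR^2\ell^{-2}\le CR^{-2}.
\end{equation}
It also shows that moving one particle changes $b$ by at most $C/\ell$ in norm.

We measure the order surviving at scale $R$ by
\[
M(R)\coloneqq\int\frac{\Sigma(k)}{(1+R^2|k|^2)^2}\,\ell^2dk,\qquad\Sigma(k)\coloneqq\E\int_\A|b(K)|^2|a(K+k)|^2\,\ell^2dK.
\]
The function $M$ is decreasing. Since $\A$ is bounded, $M(1)\le C\ell^{-2}\,\E\iint J_1(y-y')\,d|\mu^\omega|\,d|\mu^\omega|\le C$. Also,
\begin{equation}\label{eq:Mprime}
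-RM'(R)=4\int\frac{R^2|k|^2}{(1+R^2|k|^2)^3}\,\Sigma(k)\,\ell^2dk.
\end{equation}

\medskip\noindent\emph{Step 2: one disc.} For $\phi\in C_c^\infty(B_{1/2})$, define
\[
\Psi_K[\phi]\coloneqq R^{-2}\int\phi\Big(\frac{y-x}R\Big)e^{-iK\cdot y}\,d\mu^\omega(y).
\]
Let $l_K(y)\coloneqq K\cdot y^\perp/|K|$. The number $c_1\coloneqq\int\chi l_K^2>0$ does not depend on $K$. Set
\[
\Psi_K\coloneqq\Psi_K[\chi],\qquad\Xi_K\coloneqq\Psi_K[\chi l_K],\qquad\Xi'_K\coloneqq\Psi_K[\chi(l_K^2-c_1)].
\]
The last two test functions have mean zero. All three quantities are bounded by $C_0n$, where $n\coloneqq R^{-2}\mu(B(x,R))$ satisfies $\E n^2\le C$.

When $D_v$ falls on $\phi$ or on $\omega$, it produces a term of size at most $Cn/R$. Hence, uniformly in $K\in\A$,
\begin{equation}\label{eq:Dv}
D_v\Psi_K=-i|K|\,\Xi_K+O(n/R),\qquad D_v\Xi_K=-i|K|\,(c_1\Psi_K+\Xi'_K)+O(n/R).
\end{equation}

Let $\theta(z)\coloneqq z/\sqrt{1+|z|^2}$. Consider the functions of $K$ given by $\bP\coloneqq b\,\theta(\Psi)$ and $\bX\coloneqq b\,\Xi$, and put
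\[
G\coloneqq\|\bP\|^2,\qquad d\coloneqq\E\big(\|b\,\Xi\|^2+\|b\,\Xi'\|^2\big)\le C.
\]
Then $0\le G\le1$, and $G$ is $\delta$-insensitive with $\delta\le C/R$. By \eqref{eq:b} and \eqref{eq:Dv},
\begin{equation}\label{eq:DP}
\E\|D_v\bP\|^2\le C_0\kappa^2d+CR^{-2}.
\end{equation}
Lemma \ref{lem:fisher} and Proposition \ref{prop:cond} now give
\begin{equation}\label{eq:GY}
\beta^2\,\E\big(G(D_vH)^2\big)\le C_0(1+\beta)\,\E G+C_0\kappa^2d+CR^{-\al}.
\end{equation}

We apply \eqref{eq:ibp} to $f\coloneqq\operatorname{Im}\int_\A\overline{\bP}\,\bX\,\ell^2dK$. The main part of $D_vf$ comes from the term $c_1\Psi_K$ in \eqref{eq:Dv}. Because $\overline{\theta(z)}z\ge|\theta(z)|^2$, this part is at most $-\frac12c_1\kappa G$. The other parts are bounded by Cauchy--Schwarz, using \eqref{eq:b}, \eqref{eq:Dv} and \eqref{eq:DP}. We find
\[
\tfrac12c_1\kappa\,\E G\le\beta|\E(f\,D_vH)|+C_0\kappa\big(\sqrt{d\,\E G}+d\big)+CR^{-1}.
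\]
Since $|f|\le\sqrt G\,\|\bX\|$, the first term on the right is at most $\sqrt d$ times the square root of the right side of \eqref{eq:GY}. Young's inequality then gives
\[
\E G\le C_0\Lambda d+CR^{-\al},\qquad\Lambda\coloneqq1+\frac{1+\beta}{\kappa^2}.
\]

It remains to remove the truncation. Let $Y\coloneqq\nu(R^{-2}\chi((\cdot-x)/R))$, so that $|\Psi_K|\le1+Y$. Distinguishing the cases $|\Psi_K|\le2$ and $|\Psi_K|>2$, we get $|\Psi_K|^2\le5|\theta(\Psi_K)|^2+4Y^2$. By \eqref{eq:L2},
\begin{equation}\label{eq:disc}
\E\|b\,\Psi\|^2\le C_0\Lambda d+CR^{-\al}.
\end{equation}

\medskip\noindent\emph{Step 3: the differential inequality.} As a function of $x\in\R^2$, $\Psi_K[\phi]$ vanishes outside $B_{2\ell}$. By Plancherel's theorem,
\[
\ell^{-2}\int|\Psi_K[\phi]|^2dx=(2\pi)^{-2}\int|\wh\phi(-Rk)|^2|a(K+k)|^2\,\ell^2dk.
\]
The two mean-zero test functions satisfy $|\wh\phi(k)|^2\le C_0|k|^2(1+|k|^2)^{-3}$, uniformly in $K$. So \eqref{eq:Mprime} gives $\ell^{-2}\int d\,dx\le-C_0RM'(R)$. On the other hand,
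\[
(1+|k|^2)^{-2}\le C_0|\wh\chi(k)|^2+C_0|k|^2(1+|k|^2)^{-3}.
\]
Integrating \eqref{eq:disc} over $x\in B_{2\ell}$ against $\ell^{-2}dx$ therefore yields
\[
M(R)\le-C_0\Lambda\,RM'(R)+CR^{-\al},\qquad2\le R\le\sqrt\ell.
\]
Let $\eta_0\coloneqq\min\{(C_0\Lambda)^{-1},\al/2\}$. As $M'\le0$, we get $(R^{\eta_0}M)'\le CR^{\eta_0-\al-1}$, which is integrable at infinity. Hence
\begin{equation}\label{eq:M}
M(\sqrt\ell)\le C\ell^{-\eta_0/2}.
\end{equation}

\medskip\noindent\emph{Step 4: the supremum.} Let $A$ be the supremum in \eqref{eq:main}, and let $\bar n\coloneqq1+\ell^{-2}\mu(B_\ell)$. Then $A\le\bar n$ and $|\nabla a|\le\ell\bar n$. So $|a|\ge A/2$ on the disc of radius $A/(2\ell\bar n)\le1/(2\ell)$ around a maximizer, and this disc lies in $\A$. Restrict the integrals defining $M$ to $K$ and $K+k$ in this disc, where $|k|\le1/\ell$. This gives
\[
M(\sqrt\ell)\ge c_0\,\E\frac{A^8}{Z},\qquad Z\coloneqq\bar n^4(1+\|a\|^2).
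\]
Since $Z^{1/7}\le\bar n+1+\|a\|^2$ has bounded expectation, H\"older's inequality and \eqref{eq:M} yield
\[
\E A\le\big(\E(A^8/Z)\big)^{1/8}\big(\E Z^{1/7}\big)^{7/8}\le C\ell^{-\eta_0/16}.
\]
Finally, $\eta_0/16\ge c_0\min\{1,\kappa^2/(1+\beta)\}$. \qed

\subsection{Proof of Corollary \ref{cor}}
For (i), take $\ell=L/8$ and $\int\omega=1$. For $K\in\T^*$, the coefficient $\rho_K$ is the average over $x\in\T$ of the amplitude \eqref{eq:amp} with the window centered at $x$. The claim follows from Theorem \ref{thm:2} and translation invariance.

For (ii), limit points exist because $\mu$ has intensity one. The inequality of Theorem \ref{thm:1} passes to $P$ for bounded continuous local functions $F$ and $F'$. By a monotone class argument, it extends to every $F'$ with $\|F'\|\le1$ that is measurable with respect to the configuration outside $\overline{B_R}$. If $F'$ is tail measurable, we may let $R\to\infty$. So $\tau_\zeta F$ and $F$ have the same conditional expectation given the tail $\sigma$-field. Apply this to a countable determining family of functions $F$ and to rational $\zeta$, and extend to all $\zeta$ by continuity. The last assertion follows from Fatou's lemma, because the supremum in \eqref{eq:main} is a continuous function of $\mu$. \qed

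\appendix
\section{Bilinear forms}\label{sec:app}
This appendix concerns the classical gas and uses only the first bound in \eqref{eq:L2}. All test functions and kernels are smooth, with rapidly decaying derivatives. Let $r,r'\ge\frac12$. Since $\nu=(1-r^2\Delta)^2(J_r*\nu)$, Cauchy--Schwarz gives
\begin{equation}\label{eq:lin}
\E|\nu(\phi)|\le Cr^{-2\al}\int\big(\E|(1-r^2\Delta)^2\phi(x)|^2\big)^{1/2}dx
\end{equation}
for any $\phi$, possibly random. For a deterministic kernel, set
\[
\|\K\|_{r,r'}\coloneqq\sum_{|\gamma|,|\gamma'|\le4}\big\|(r\partial_x)^\gamma(r'\partial_y)^{\gamma'}\K\big\|_{L^1(\R^4)}.
\]

\begin{lemma}\label{lem:bil}
We have $\E\big|\iint\K\,d\nu\,d\nu\big|\le C(rr')^{-2\al}\|\K\|_{r,r'}$.
\end{lemma}
\begin{proof}
The integral equals
\[
\iint\big[(1-r^2\Delta_x)^2(1-r'^2\Delta_y)^2\K\big]\,(J_r*\nu)(x)\,(J_{r'}*\nu)(y)\,dx\,dy.
\]
Apply Cauchy--Schwarz and \eqref{eq:L2}.
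\end{proof}

\begin{lemma}[Freezing the coefficient]\label{lem:freeze}
Let $f,\tilde f$ be fixed Schwartz functions with $f$ even, and write $f_r=r^{-2}f(\cdot/r)$. Let $\frac12\le r\le R$. Suppose that $c(x,y)$ is smooth, satisfies $|\nabla^jc|\le C_0R^{-j}$ for $j\le9$, and vanishes unless $[x,y]$ meets $B_{3R}$. Then
\[
\iint c(x,y)\,(f_r*\tilde f_r)(x-y)\,d\nu(x)d\nu(y)=\int c(z,z)\,(f_r*\nu)(z)\,(\tilde f_r*\nu)(z)\,dz+\OE(Rr^{1-4\al}).
\]
\end{lemma}
\begin{proof}
The difference of the two forms has the kernel
\[
\K(x,y)=\int\big(c(x,y)-c(z,z)\big)f_r(x-z)\tilde f_r(z-y)\,dz.
\]
Put $\varsigma\coloneqq|x-z|+|y-z|$. The factor $c(x,y)-c(z,z)$ vanishes unless $|z|\le3R+\varsigma$, and it is at most $C_0\varsigma/R$. If at least one of the operators $r\partial_x$, $r\partial_y$ falls on it, the result is at most $C_0r/R$. These operators preserve the form of $f_r$ and $\tilde f_r$. Integrating first in $z$, with $x-z$ and $y-z$ fixed, we get $\|\K\|_{r,r}\le CR^2\cdot r/R$. Apply Lemma \ref{lem:bil}.
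\end{proof}

\end{document}
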